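\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{{\rm i}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\pr}{\operatorname{pr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Saddle towers meeting at a point]{Saddle towers meeting at a point:\\
Minimal surfaces asymptotic to polyhedral cones}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a connected, properly embedded minimal surface in $\R^3$ at bounded
distance from the three coordinate planes. It has handles along the six
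half-axes, modelled far out on Scherk towers, and it resolves the triple point
at the origin. More generally, the cone over the edges of any regular or
quasi-regular polyhedron is the tangent cone at infinity of a connected embedded
minimal surface, with the least multiplicity that parity allows. In particular,
the density at infinity need not be an integer, and icosahedral symmetry is
possible.

These surfaces have infinite genus and are not periodic. We solve all their
period problems at once, by minimizing the area of a conjugate disk plus the
number of edges of its boundary.
\end{abstract}

\maketitle

\section{Introduction}

Scherk's singly periodic surface desingularizes two intersecting planes, and
Karcher's saddle towers~\cite{karcher1988} desingularize half-planes with a
common boundary line. Traizet~\cite{traizet1996,traizet2001} used Scherk towers
to desingularize arrangements of vertical planes. Chen and
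Traizet~\cite{saddle1} and Chen~\cite{saddle2} extended this to products
$\Gamma\times\R$, where $\Gamma$ is a balanced planar graph. In all these
constructions the towers are parallel. In the constructions of
Kapouleas~\cite{kapouleas1997,kapouleas2011} the towers may bend, but triple
points of intersection are excluded. The aim of this paper is to let the towers
meet.

What is missing at a triple point is a model: a connected embedded minimal
surface that looks from afar like three planes through a point. This is an
instance of a basic question. \emph{Which cones are tangent cones at infinity of
connected, properly embedded minimal surfaces in $\R^3$?} Below density three
the surfaces themselves are classified. They are the plane, the catenoid and the
Scherk towers, as proved by Meeks and Wolf~\cite{meeks2007} for surfaces with
infinite symmetry group and recently by Bi~\cite{bi2026} in general. At higher
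densities, the examples that we have found in the literature have finite total
curvature or are singly periodic. Their cones are multiples of a plane, or
unions of half-planes with a common boundary line.

Our main result (Theorem~\ref{thm:main} below) provides cones with a true
vertex. \emph{For every regular or quasi-regular polyhedron, there is a
connected, properly embedded minimal surface at bounded distance from the cone
over its edges.} The octahedron gives the three coordinate planes. The
tetrahedron gives Plateau's soap film singularity with multiplicity two, a cone
that is neither a cylinder nor a union of planes.

\medskip

The gluing methods cited above do not apply here. The cone has no length scale,
so near the vertex there is no small parameter. Moreover, the surface must have
infinite genus and cannot be periodic, so there are infinitely many period
problems.

We use a variational argument instead. A fundamental piece of the surface is a
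disk whose boundary alternates between two mirror planes. The conjugate disk is
then bounded in part by a planar staircase. We minimize
\[
	(\text{area of the conjugate disk})+(\text{number of steps})
\]
over all staircases with given endpoints. The Euler--Lagrange equations are
exactly the period conditions. The second term fixes the size of the handles,
and minimality gives estimates that do not depend on how many handles there are.
We can therefore let the staircase become infinitely long.

\begin{remark}
Several ingredients have a history. The conjugate Plateau construction in a
tetrahedron is due to Smyth~\cite{smyth1984} for contours with four edges, and
was developed by Karcher~\cite{karcher1989}. Period problems of arbitrarily
large dimension were solved by Weber and Wolf~\cite{weber2002} through
Teichm\"uller theory. Reflection-symmetric minimal surfaces of large genus were
obtained by eigenvalue optimization in~\cite{kkms}. Our functional is a
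geometric relative of the Kohn--M\"uller model of twinning in
crystals~\cite{kohn1994,giuliani2012}, in which the harmonic energy of a
sawtooth competes with the number of its teeth.
\end{remark}

Section~\ref{sec:result} describes the cones and states the results, and
Section~\ref{sec:examples} discusses the individual cases. All proofs are in
Section~\ref{sec:proof}. The key estimate is Proposition~\ref{prop:key}.

\section{Main result}\label{sec:result}

\subsection{Polyhedral cones}

Let $Q$ be a Platonic solid, a cuboctahedron or an icosidodecahedron, centered
at the origin. Let $K$ be the union of the rays from the origin that meet an
edge of $Q$. The rays through the vertices of $Q$ are called \emph{axes}. Put
\[
	\mu=\begin{cases}
		1 & \text{if the vertices of $Q$ have even degree},\\
		2 & \text{if they have odd degree}.
	\end{cases}
\]
A \emph{tangent cone at infinity} of a minimal surface $M$ is a varifold limit
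of $R_i^{-1}M$ for some $R_i\to\infty$.

\begin{remark}
If $\mu=2$, then $K$ with multiplicity one is not a tangent cone at infinity of
any properly embedded minimal surface. Otherwise, by Allard's theorem, a circle
around an axis would cross the surface transversally an odd number of times.
\end{remark}

\subsection{Reflection data}

Let $G$ be the symmetry group of $Q$, except for the octahedron. In that case
$G$ is the symmetry group of a regular tetrahedron whose edge midpoints are the
vertices of $Q$. The group $G$ is generated by the reflections in the walls of a
\emph{chamber}
\[
	T=\{x\in\R^3 : \nu_j\cdot x\ge0,\ j=1,2,3\},\qquad |\nu_j|=1 .
\]
Each orbit meets $T$ exactly once, and the stabilizer of a point of $T$ is
generated by the reflections in the walls that contain it. One edge of $T$ is an
axis. We label the walls so that this axis is
$\R_+e\subset\nu_1^\perp\cap\nu_2^\perp$, with $|e|=1$. The dihedral angles of
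$T$ are listed in Table~\ref{tab:data}.

Define a unit vector $m\perp e$, an angle $\omega\in(0,\pi/2)$, and two more
unit vectors by
\[
	\nu_3=-\cos\omega\,m+\sin\omega\,e,\qquad v=e\times m,\qquad \nu_4=-e .
\]
No dihedral angle is obtuse, so
\begin{equation}\label{eq:acute}
	\nu_i\cdot\nu_j\le0\quad\text{for } 1\le i<j\le4,
	\qquad m\cdot\nu_1\ge0,\quad m\cdot\nu_2\ge0 .
\end{equation}
Only one dihedral angle of $T$ is a right angle. Solving for the coefficients of
$m$ in the basis $\nu_1,\nu_2$ of $e^\perp$, and then using $v\cdot m=0$, we find
\begin{equation}\label{eq:signs}
	m=a_1\nu_1+a_2\nu_2\ \text{ with } a_1,a_2>0,\qquad
	(v\cdot\nu_1)(v\cdot\nu_2)<0 .
\end{equation}
The \emph{wing} is the planar sector
\[
	W=\{sm+ze : 0\le s\le z\tan\omega\}\subset T .
\]
It is the cone over the altitude from $e$ in the spherical triangle
$T\cap\mathbb S^2$. This altitude is the radial projection of half an edge of
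$Q$, so $K=\bigcup_{g\in G}gW$. If $\mu=1$, the interior of $W$ lies in the
interior of $T$. If $\mu=2$, then $W$ lies in a wall. Hence exactly $\mu$
elements $g\in G$ satisfy $gW=W$, and the other images of $W$ avoid its
interior.

\subsection{The surfaces}

Here and below, $c$ and $C$ denote positive constants that depend only on $Q$.
We write $B_r(q)$ for open balls in $\R^3$, and $B_r=B_r(0)$.

\begin{theorem}[Polyhedral cones]\label{thm:main}
For each of the seven polyhedra $Q$, there is a connected, properly embedded,
$G$-invariant minimal surface $M\subset\R^3$ without boundary such that
\begin{enumerate}
	\item the Hausdorff distance between $M$ and $K$ is finite;
	\item $M$ has quadratic area growth, and its unique tangent cone at infinity
	is $K$ with multiplicity $\mu$;
	\item $M$ has bounded curvature and one end;
	\item $cR\le\genus(M\cap B_R)\le CR$ for all large $R$.
\end{enumerate}
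\end{theorem}

When $\mu=1$, the cone $K$ is a union of planes, two of which cross along each
axis. We can then identify the towers. This is the only statement that depends
on~\cite{bi2026}.

\begin{theorem}[Scherk towers along the axes]\label{thm:towers}
Assume that $\mu=1$ and let $t_i\to+\infty$. Then a subsequence of $M-t_ie$
converges smoothly to a singly periodic Scherk surface. Its tangent cone at
infinity consists of the two planes of $K$ that contain $e$.
\end{theorem}

The construction also desingularizes a periodic arrangement with triple points.

\begin{theorem}[The cubic grid]\label{thm:grid}
The union of the planes $\{\xi_i\in2\Z\}$, $i=1,2,3$, with multiplicity one, is
a varifold limit of connected, embedded, triply periodic minimal surfaces.
\end{theorem}

\begin{remark}
The method needs two mirrors through each axis, so it does not treat three
planes at arbitrary angles. We do not prove that $M$ is unique, nor that the
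limit in Theorem~\ref{thm:towers} has a period independent of the sequence.
\end{remark}

\section{Examples}\label{sec:examples}

The seven cases are collected in Table~\ref{tab:data}. The density at infinity
is $\lim\area(M\cap B_R)/\pi R^2=|G|\,\omega/2\pi$.

\begin{table}[htb]
\begin{tabular}{lccccc}
\hline
$Q$ & angle at $e$ & other angles & $|G|$ & $\mu$ & density\\
\hline
octahedron & $\pi/2$ & $\pi/3,\ \pi/3$ & $24$ & $1$ & $3$\\
cuboctahedron & $\pi/2$ & $\pi/3,\ \pi/4$ & $48$ & $1$ & $4$\\
icosidodecahedron & $\pi/2$ & $\pi/3,\ \pi/5$ & $120$ & $1$ & $6$\\
tetrahedron & $\pi/3$ & $\pi/2,\ \pi/3$ & $24$ & $2$ & $\approx3.65$\\
cube & $\pi/3$ & $\pi/2,\ \pi/4$ & $48$ & $2$ & $\approx4.70$\\
dodecahedron & $\pi/3$ & $\pi/2,\ \pi/5$ & $120$ & $2$ & $\approx6.97$\\
icosahedron & $\pi/5$ & $\pi/2,\ \pi/3$ & $120$ & $2$ & $\approx10.57$\\
\hline
\end{tabular}
\medskip
\caption{Dihedral angles of the chamber, and the resulting cones.}
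\label{tab:data}
\end{table}

\begin{example}[The triple point]\label{ex:triple}
For the octahedron we may take coordinates $(\xi_1,\xi_2,\xi_3)$ in which
\[
	T=\{|\xi_2|\le\xi_1\le\xi_3\},\qquad e=(0,0,1),\qquad m=(1,0,0),\qquad
	\omega=\pi/4 .
\]
Then $W=T\cap\{\xi_2=0\}$, and $K$ is the union of the coordinate planes. The
surface $M$ has infinite genus and is invariant under no translation. Its
density is three, the first value beyond the classification in~\cite{bi2026}.
\qed
\end{example}

\begin{example}[Plateau's cone]
For the tetrahedron, $K$ is the cone formed by six soap films meeting at a
point. The surface $M$ has two sheets along each film, and the sheets are joined
by handles along the four axes. Its density $\frac6\pi\arccos(-\frac13)$ is not
an integer. \qed
\end{example}

\begin{example}[Icosahedral symmetry]
The icosidodecahedron gives a desingularization of six planes, with thirty
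axes. Like the surfaces for the dodecahedron and the icosahedron, it has the
full icosahedral symmetry. \qed
\end{example}

\section{Construction}\label{sec:proof}

Fix $L\ge1$. We build a minimal surface $M_L$ in a ball of radius $L$, and let
$L\to\infty$ in Section~\ref{ssec:limit}. \emph{The constants $c$ and $C$ never
depend on $L$.}

\subsection{Conjugate Plateau problem}

\begin{definition}
A \emph{monotone path} is a polygonal path $\sigma$ from $0$ to $Lm$ whose edge
vectors are nonnegative combinations of $\nu_1$ and $\nu_2$. It is a
\emph{staircase} if its edges point alternately in the directions $\nu_1$ and
$\nu_2$, starting with either one. The edges of a staircase are called
\emph{steps}, and $\#\sigma$ is their number.
\end{definition}

By~\eqref{eq:signs}, every staircase has steps in both directions. The vectors
$\nu_1,\nu_2$ are linearly independent, so on any monotone path
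\begin{equation}\label{eq:chord}
	\text{the subarc between $q$ and $q'$ has length at most } C|q-q'| .
\end{equation}

We close a monotone path $\sigma$ to a Jordan polygon $\Gamma_\sigma$ by two
edges. The first goes from $Lm$ to $Lm-L\tan\omega\,e$, in the direction
$\nu_4$. The second returns to $0$, in the direction $\nu_3$. An edge traversed
in the direction $\nu_j$ is said to be of \emph{type $j$}. Let $\pr$ be the
orthogonal projection along $v$. By~\eqref{eq:acute}, it maps $\Gamma_\sigma$
monotonically onto the boundary of the triangle $\Delta$ with vertices $0$,
$Lm$ and $Lm-L\tan\omega\,e$. This triangle has area
$|\Delta|=\frac12L^2\tan\omega$.

Let $A(\sigma)$ be the least area of a disk spanning $\Gamma_\sigma$. We recall
some classical facts; see~\cite[Chapter~4]{dhs}. Let $D$ be the open unit disk,
with polar coordinates $(\rho,\vartheta)$. The number $A(\sigma)$ is also the
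infimum of $\frac12\int_D|\nabla Z|^2$ over maps $Z\in H^1\cap C^0(\overline D)$
that send $\partial D$ monotonically onto $\Gamma_\sigma$. The infimum is
attained by a conformal harmonic map $Z$ that is a homeomorphism on $\partial D$.
We take it to respect the orientation of $\Gamma_\sigma$. It extends
analytically across the interior of each edge, by Schwarz reflection.

By the Rad\'o--Kneser theorem, $\pr\circ Z$ is a diffeomorphism from $D$ onto
the interior of $\Delta$. So $S=Z(D)$ is a minimal graph, and its oriented unit
normal $N$ satisfies
\begin{equation}\label{eq:graph}
	N\cdot v>0\quad\text{in } D .
\end{equation}
Extend $N$ to a divergence-free unit vector field that is invariant along $v$.
Let $\Delta'$ be a compact convex subset of the interior of $\Delta$, and apply
the divergence theorem to the part of the convex set
$B_r(q)\cap\pr^{-1}(\Delta')$ below $S$. The boundary of this convex set has
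area at most $4\pi r^2$. Letting $\Delta'$ exhaust the interior, we get
\begin{equation}\label{eq:areaS}
	\area(S\cap B_r(q))\le4\pi r^2\quad\text{for all } q,\,r .
\end{equation}

Let $X$ be the conjugate of $Z$, so that $Z+\ii X$ is holomorphic. It is defined
up to translation, and has the same metric and the same normal $N$ as $Z$. Since
$\Gamma_\sigma$ is rectifiable, the derivative of $Z+\ii X$ lies in the Hardy
space of exponent one. Hence $X$ is continuous on $\overline D$ and absolutely
continuous on $\partial D$. There we have $X_\vartheta=Z_\rho$ and
$X_\rho=-Z_\vartheta$. Applying Green's formula on the disks $\{\rho<r\}$ and
letting $r\to1$ gives
\begin{equation}\label{eq:green}
	\int_D\nabla\psi\cdot\nabla Z=\oint\psi\,dX,\qquad
	\int_D\nabla\psi\cdot\nabla X=-\oint\psi\,dZ
\end{equation}
for every $\psi\in H^1\cap C^0(\overline D)$, where $\oint$ is the integral over
$\partial D$.

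We identify $\partial D$ with $\Gamma_\sigma$ through $Z$, and write $d\ell$ for
arclength, which is the same for $X$ and $Z$. Put
\[
	x_j=\nu_j\cdot X\quad(j=1,2,3),\qquad z=e\cdot X .
\]
On an edge of type $j$ we have $dZ=\nu_j\,d\ell$. By conformality, $\nu_j\cdot X$
is constant on such an edge, and the inward conormal of $X$ is $\nu_j$.

We compare different paths in two ways.

\begin{lemma}\label{lem:compare}
Let $\sigma$ be a monotone path.
\begin{enumerate}
	\item For any other monotone path $\sigma'$, the difference
	$|A(\sigma)-A(\sigma')|$ is at most the area of the region of $e^\perp$
	between the two paths.
	\item Let $\varphi$ be a Lipschitz function on $\R^3$ that is piecewise linear
	on $\sigma$ and vanishes on the two closing edges. Let $j\in\{1,2\}$ and
	$\delta\in\R$. If $q\mapsto q+\delta\varphi(q)\nu_j$ maps $\sigma$ bijectively
	to a monotone path $\sigma_\delta$, then
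	\[
		A(\sigma_\delta)\le A(\sigma)-\delta\oint x_j\,d\varphi
		+\frac{\delta^2}2\int_D|\nabla(\varphi\circ Z)|^2 .
	\]
\end{enumerate}
\end{lemma}

\begin{proof}
Monotone paths are graphs over the line $\R(\nu_1+\nu_2)$. So the linear
homotopy between $\sigma$ and $\sigma'$ sweeps the region between them once.
Attaching this homotopy to a spanning disk proves (1). For (2), expand the
energy of $Z+\delta(\varphi\circ Z)\nu_j$. By~\eqref{eq:green}, the linear term
is $\delta\oint\varphi\,dx_j=-\delta\oint x_j\,d\varphi$.
\end{proof}

\subsection{Solving the period problem}

The period problem asks that all edges of the same type be mapped by $X$ into
the same plane. We solve it by minimizing
\[
	F(\sigma)=A(\sigma)+\#\sigma
\]
over all staircases.

\begin{proposition}\label{prop:min}
The functional $F$ attains its minimum. Let $\sigma$ be a minimizer, with steps
of lengths $\ell_1,\dots,\ell_n$ in this order. Then
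\begin{enumerate}
	\item $|\Delta|\le A(\sigma)\le|\Delta|+CL$;
	\item $\ell_i\ell_{i+1}\ge1$ for $1\le i\le n-2$;
	\item after a translation of $X$, we have $x_j=0$ on every edge of type $j$,
	for $j=1,2,3$;
	\item on the edge of type $4$ we then have $z=H$, where $L\le H\le L+C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Along a minimizing sequence $\#\sigma$ is bounded, so we may assume that the
step lengths converge. Deleting the steps of limit length zero and merging their
neighbors does not increase the number of steps. By Lemma~\ref{lem:compare}(1),
the limit is a minimizer.

The straight path from $0$ to $Lm$ has $A=|\Delta|$. A staircase made of
$\lceil L\rceil$ equal pairs of steps encloses an area at most $CL$ with it.
This gives the upper bound in (1). The lower bound follows by projection.

For (2), interchange the steps $i$ and $i+1$. The step $i$ then merges with the
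step $i+2$, so $\#\sigma$ drops by at least one. The two paths enclose a
parallelogram of area at most $\ell_i\ell_{i+1}$, and (2) follows from
minimality.

For (3), let the steps $i-1$ and $i+1$ be of type $j$. On $\Gamma_\sigma$, let
$\varphi$ increase linearly from $0$ to $1$ along the step $i-1$, equal $1$ on
the step $i$, decrease linearly to $0$ along the step $i+1$, and vanish
elsewhere. Extend it to a Lipschitz function on $\R^3$. For small $\delta$ of
either sign, $\sigma_\delta$ is a staircase with $n$ steps. So
Lemma~\ref{lem:compare}(2) gives $\oint x_j\,d\varphi=0$. This says that $x_j$
has the same value on the steps $i-1$ and $i+1$. Therefore $x_j$ has a single
value on all edges of type $j$, for $j=1,2$. This is trivially true for $j=3$.
As $\nu_1,\nu_2,\nu_3$ form a basis, a translation makes the three values zero.

Finally, \eqref{eq:green} and (3) give
\[
	2A(\sigma)=\int_D|\nabla X|^2=-\oint X\cdot dZ=HL\tan\omega ,
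\]
so (4) follows from (1).
\end{proof}

From now on $\sigma$ is a minimizer, $X$ is normalized as above, and
$P=P_L=X(\overline D)$.

\subsection{Embeddedness}

Put $x_4=H-z$, so that $x_4=0$ on the edge of type $4$. We first show that $P$
lies in the tetrahedron $T\cap\{x\cdot e\le H\}$.

\begin{proposition}\label{prop:inside}
For $1\le j\le4$, the function $x_j$ is positive at every point of $\overline D$
that is not on a closed edge of type $j$.
\end{proposition}

\begin{proof}
Let $\psi\ge0$ vanish on the edges of type $j$. By~\eqref{eq:green}
and~\eqref{eq:acute},
\begin{equation}\label{eq:super}
	\int_D\nabla\psi\cdot\nabla x_j
	=-\sum_{i\ne j}(\nu_i\cdot\nu_j)\int_{\text{type }i}\psi\,d\ell\ge0 .
\end{equation}
Taking $\psi=\max(-x_j,0)$ gives $\nabla\psi=0$. Hence $\psi=0$ and $x_j\ge0$.
The function $x_j$ is not constant, because its conjugate is not. So it is
positive in $D$. Near a boundary point that is not on a closed edge of type $j$,
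inequality~\eqref{eq:super} says that the even reflection of $x_j$ across
$\partial D$ is superharmonic. So $x_j$ is positive at that point too.
\end{proof}

The next statement is a version of Krust's theorem on conjugate graphs that
includes the boundary.

\begin{proposition}\label{prop:graph}
The function $z$ is strictly increasing along $\sigma$, from a value $z_0$ to
$H$. Let $s_0(t)\ge0$ be the value of $m\cdot X$ at the point of $\sigma$ where
$z=t$. Then $\pr\circ X$ is a homeomorphism from $\overline D$ onto
\[
	\Omega=\{sm+te : z_0\le t\le H,\ s_0(t)\le s\le t\tan\omega\}\subset W ,
\]
and $P$ is a minimal graph over the interior of $\Omega$.
\end{proposition}

\begin{proof}
The harmonic function $e\cdot Z$ is negative in $D$ and vanishes on $\sigma$. By
Hopf's lemma, $z_\vartheta=e\cdot Z_\rho>0$ on each open step. Moreover
$m\cdot X=a_1x_1+a_2x_2\ge0$.

Each closing edge projects to a side of $\Delta$. So Hopf's lemma also shows
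that $Z$ has no branch point in the interior of these edges. Across them, $X$
extends by reflection in a plane parallel to $v$. The Jacobi field $N\cdot v$
then extends evenly. It is nonnegative by~\eqref{eq:graph}, hence positive by
the strong maximum principle. From $X_\vartheta=Z_\vartheta\times N$ we obtain
\[
	\frac{dz}{d\ell}=-\cos\omega\,(N\cdot v)<0\ \text{ on the edge of type 3},
	\qquad
	\frac{d(m\cdot X)}{d\ell}=N\cdot v>0\ \text{ on the edge of type 4}.
\]

Let $z_0<t<H$. Then $z=t$ at exactly two points of $\partial D$, one on $\sigma$
and one on the edge of type $3$. By~\eqref{eq:graph} we have $N\ne\pm e$, so $z$
has no critical point in $D$. By the maximum principle, no open set is enclosed
by $\{z=t\}$. So this level set is a single arc joining the two points. Its
image is tangent to $N\times e$, and $m\cdot(N\times e)=N\cdot v>0$. Thus
$m\cdot X$ is strictly monotone along the arc. Its values at the ends are
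$s_0(t)$ and $t\tan\omega$, and $s_0(t)<t\tan\omega$ because $x_3>0$ at the
first end. Finally, $\{z=z_0\}$ is the initial point of $\sigma$, and $\{z=H\}$
is the edge of type $4$.
\end{proof}

\begin{proposition}\label{prop:embedded}
The set $M_L=B_L\cap\bigcup_{g\in G}gP$ is a smooth minimal surface, properly
embedded in $B_L$.
\end{proposition}

\begin{proof}
Remove the closed edge of type $4$ from $\overline D$. Its image lies outside
$B_L$, since $H\ge L$. Take one copy of what remains for each $g\in G$. Glue the
copies $g$ and $gr_j$ along the edges of type $j$, where $r_j$ is the reflection
in $\nu_j^\perp$. At a corner whose two walls meet at the angle $\pi/k$, there
are $2k$ copies, and they form a disk. We obtain a Riemann surface $\Sigma$, on
which the maps $gX$ define a continuous map $\widehat X$. This map is harmonic
across the open edges by Schwarz reflection. It is bounded near the corners,
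hence harmonic there too. So $\widehat X$ is a branched minimal immersion.

Suppose that $gX(p)=g'X(p')$. Both $X(p)$ and $X(p')$ lie in $T$, so they are
equal, and $p=p'$ by Proposition~\ref{prop:graph}. Then $g^{-1}g'$ is a product
of reflections in walls containing $X(p)$. By Proposition~\ref{prop:inside},
these are the walls of the edges that contain $p$. So $(g,p)$ and $(g',p')$ are
the same point of $\Sigma$, and $\widehat X$ is injective. A minimal surface in
$\R^3$ is never locally injective at a branch point. Hence $\widehat X$ is an
immersion. Properness follows from the compactness of $P$.
\end{proof}

\subsection{Uniform estimates}

The size of the largest handle is measured by
\[
	d=\max_\sigma\,(x_1+x_2)>0 .
\]
The curve $X(\sigma)$ lies within distance $Cd$ of the line $\R e$. We now show
that $d$ controls the whole piece $P$, and then use minimality to bound $d$. Put
\[
	u=v\cdot Z,\qquad w=v\cdot X .
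\]
Note that $u=0$ on the two closing edges.

\begin{lemma}\label{lem:slab}
We have $|w|\le Cd$ on $\overline D$.
\end{lemma}

\begin{proof}
We have $|w|\le C_0d$ on $\sigma$, since $v\perp e$. Let
$\psi=\max(\pm w-C_0d,0)$. Then $\psi=0$ on $\sigma$, and $du=0$ on the rest of
$\partial D$. So $\int_D\nabla\psi\cdot\nabla w=-\oint\psi\,du=0$, whence
$\psi=0$.
\end{proof}

\begin{lemma}\label{lem:both}
Let $p\in\sigma$ and $j\in\{1,2\}$. Then the part of the steps of type $j$ that
lies in $B_{Cd}(p)$ has total length at least $cd$.
\end{lemma}

\begin{proof}
Let $d\le R\le L/2$. Take a function $\chi\colon\R^3\to[0,1]$ that equals $1$ on
$B_R(p)$, vanishes outside $B_{2R}(p)$, and is $(2/R)$-Lipschitz. We also write
$\chi$ for $\chi\circ Z$. By~\eqref{eq:areaS} and~\eqref{eq:chord},
\[
	\int_D|\nabla\chi|^2\le C,\qquad\int_\sigma\chi^2\,d\ell\le CR .
\]
By~\eqref{eq:green} with $\psi=\chi^2w$,
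\[
	\int_D\chi^2|\nabla w|^2
	=-\int_\sigma\chi^2w\,du-2\int_D\chi w\,\nabla\chi\cdot\nabla w .
\]
Lemma~\ref{lem:slab} and the Cauchy--Schwarz inequality then give
\[
	\int_D\chi^2|\nabla w|^2\le CdR+Cd^2\le CdR .
\]
Let $\lambda_j$ be the integral of $\chi^2\,d\ell$ over the steps of type $j$.
By~\eqref{eq:green} with $\psi=\chi^2$,
\[
	\big|(v\cdot\nu_1)\lambda_1+(v\cdot\nu_2)\lambda_2\big|
	=\Big|\oint\chi^2\,du\Big|
	=\Big|2\int_D\chi\,\nabla\chi\cdot\nabla w\Big|\le C\sqrt{dR}.
\]
The two coefficients have opposite signs by~\eqref{eq:signs}. Also
$\lambda_1+\lambda_2\ge R$, because $\sigma$ has length at least $L\ge2R$. Hence
$\lambda_j\ge cR-C\sqrt{dR}$ for $j=1,2$. So there is a constant $C_1\ge1$ such
that the choice $R=C_1d$ proves the lemma, provided that $C_1d\le L/2$.

If $C_1d>L/2$, the whole staircase lies in a ball $B_{Cd}(p)$, and its steps of
type $j$ have total length $a_jL$. The functions $x_1$ and $x_2$ are
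$1$-Lipschitz in arclength, and each vanishes somewhere on $\sigma$. So
$d\le CL$, and the lemma holds in this case too.
\end{proof}

\begin{proposition}\label{prop:key}
We have $d\le C$. Moreover, every step has length at most $C$, and every step
except possibly the last two has length at least $c$.
\end{proposition}

\begin{proof}
The idea is to move some length from nearby steps into the largest handle. This
splits the handle into smaller ones. It saves an area of order $d^2$, and costs
a number of steps of order $d$.

The labels $1$ and $2$ play symmetric roles. So we may assume that the maximum
$d$ is attained at a point $p$ of a step of type $1$. Then $x_2(p)=d$. At least
one endpoint of this step lies on a step of type $2$, where $x_2=0$. As $x_2$ is
$1$-Lipschitz along the step, there is a segment $I\ni p$ of the step with
\[
	|I|=d/2,\qquad x_2\ge d/2\ \text{ on } I .
\]
By Lemma~\ref{lem:both}, there is a finite union $J\subset B_{Cd}(p)$ of
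segments of steps of type $2$ with total length $|J|=cd$. On $J$ we have
$x_2=0$.

For $q\in\sigma$, let $\sigma_q$ be the subarc from $0$ to $q$, and put
\[
	\varphi(q)=\frac{|I\cap\sigma_q|}{|I|}-\frac{|J\cap\sigma_q|}{|J|} .
\]
This function vanishes at both ends of $\sigma$. We set $\varphi=0$ on the two
closing edges. Then $|\varphi|\le1$. By~\eqref{eq:chord}, $\varphi$ is supported
in a ball $B_{Cd}(p)$ and is $(C/d)$-Lipschitz on $\sigma$ for the Euclidean
distance. A point $q\in\sigma$ is at distance at least $|q|\sin\omega$ from the
edge of type $3$, and at least $|q-Lm|$ from the edge of type $4$. So $\varphi$
is $(C/d)$-Lipschitz on all of $\Gamma_\sigma$. Extend it to $\R^3$ with the
same Lipschitz constant, truncate at $\pm1$, and multiply by a cutoff function.
We obtain a $(C/d)$-Lipschitz extension supported in a larger ball $B_{Cd}(p)$.
By~\eqref{eq:areaS},
\[
	\int_D|\nabla(\varphi\circ Z)|^2\le C .
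\]
On the other hand,
\[
	\oint x_2\,d\varphi=\frac1{|I|}\int_Ix_2\,d\ell\ge\frac d2 .
\]

Let $0<\delta<|J|$. The map $q\mapsto q+\delta\varphi(q)\nu_2$ shortens the
segments of $J$ by the factor $1-\delta/|J|$. It tilts $I$ into a segment with
vector $|I|\nu_1+\delta\nu_2$, and it translates each remaining segment. So the
image $\sigma_\delta$ is a monotone path, and Lemma~\ref{lem:compare}(2) gives
\[
	A(\sigma_\delta)\le A(\sigma)-\tfrac12\delta d+C\delta^2 .
\]
Choosing $\delta$ to be a small constant times $d$, we get
$A(\sigma_\delta)\le A(\sigma)-cd^2$.

Now replace the tilted segment by $\lceil d\rceil$ equal pairs of steps. This
produces a staircase $\sigma'$ with
$\#\sigma'\le\#\sigma+2\lceil d\rceil+1$. The region between $\sigma'$ and
$\sigma_\delta$ has area at most $Cd^2/\lceil d\rceil\le Cd$. By
Lemma~\ref{lem:compare}(1) and the minimality of $\sigma$,
\[
	0\le F(\sigma')-F(\sigma)\le-cd^2+C(d+1) .
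\]
Therefore $d\le C$.

By~\eqref{eq:chord}, the midpoint of a step of length $\ell$ is at distance at
least $c\ell$ from all other steps. So Lemma~\ref{lem:both} gives
$\ell\le Cd\le C$. The lower bound then follows from
Proposition~\ref{prop:min}(2).
\end{proof}

In Proposition~\ref{prop:graph} we now have $s_0\le C$, and so
$z_0=s_0(z_0)\cot\omega\le C$. Together with Lemma~\ref{lem:slab}, this gives
the following description:
\begin{equation}\label{eq:shape}
	\begin{gathered}
		\text{$P$ is the graph over $\Omega$ of a function bounded by $C$, and}\\
		\{sm+te\in W : s\ge C,\ t\le H\}\subset\Omega\subset W .
	\end{gathered}
\end{equation}

\begin{lemma}\label{lem:genus}
For $L\ge C$, $|q|\le L/10$ and $1\le r\le L/10$, we have
\[
	\area(M_L\cap B_r(q))\le Cr^2,\qquad\genus(M_L\cap B_r(q))\le Cr .
\]
\end{lemma}

\begin{proof}
The area of $M_L$ is at most $|G|A(\sigma)\le CL^2$. So the monotonicity formula
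gives the area bound, in fact for all $r\le L/2$.

Fix a unit vector $f$ in the interior of $T$, so that $f\cdot\nu_j\ge c$ for
$j=1,2,3$. By Proposition~\ref{prop:key}, a step whose image under $X$ meets
$B_r(q)$ has its whole image in $B_{r'}(q)$, where $r'=r+C$. Let $\chi$ be a
nonnegative $(2/r')$-Lipschitz function that equals $1$ on $B_{r'}(q)$ and
vanishes outside $B_{2r'}(q)$. For large $L$, the function $\chi\circ X$
vanishes on the edge of type $4$. By~\eqref{eq:green} and the area bound,
\[
	c\oint(\chi\circ X)\,d\ell\le\oint(\chi\circ X)\,d(f\cdot Z)
	=-\int_D\nabla(\chi\circ X)\cdot\nabla(f\cdot X)\le Cr .
\]
All steps but two have length at least $c$. So at most $Cr$ steps have an image
that meets $B_r(q)$. The same holds for the balls $gB_r(q)$, $g\in G$.

Consider the open subsurface of $\Sigma$ formed by the $|G|$ open disks, the
open edges whose closed image meets $B_r(q)$, and the corners whose image lies
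in $B_r(q)$. It contains the preimage of $B_r(q)$. Removing these corners does
not change its genus. What remains retracts onto a graph with at most $Cr$
edges, so the genus is at most $Cr$.
\end{proof}

\subsection{Passing to the limit}\label{ssec:limit}

We use the following compactness theorem; see~\cite[Theorem~1.1]{white2018}.
Let $M_i$ be minimal surfaces, properly embedded in open sets that exhaust
$\R^3$, with area and genus uniformly bounded on compact sets. Then a
subsequence converges, possibly with multiplicity, to a smooth properly embedded
minimal surface $M'$. Along each component of $M'$, either the convergence is
smooth with multiplicity one, or the component is stable. By monotonicity, the
convergence also holds locally in the Hausdorff sense.

\begin{lemma}\label{lem:limit}
Assume that such a limit $M'$ is at finite Hausdorff distance from a cone $K'$,
where $K'$ is a finite union of planar sectors and is not contained in a plane.
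Then $M'$ is connected, and the convergence is smooth with multiplicity one. If
$M'$ has quadratic area growth, it has infinite genus.
\end{lemma}

\begin{proof}
The sets $R^{-1}M'$ converge to $K'$ as $R\to\infty$. If $M'$ were a union of
parallel planes, $K'$ would be invariant under the translations of a plane. This
is impossible. So $M'$ is connected, by the strong half-space
theorem~\cite{hoffman1990}. It is not a plane, hence not
stable~\cite{fischer1980}, so the convergence is smooth with multiplicity one.

If $M'$ had quadratic area growth and finite genus, the compactness theorem
would apply to the surfaces $R^{-1}M'$. Then $K'$ would be smooth. But a smooth
cone is a plane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:genus}, the surfaces $M_L$ converge along a sequence
$L\to\infty$ to a properly embedded, $G$-invariant minimal surface $M$.
By~\eqref{eq:shape}, the Hausdorff distance between $M$ and $K$ is at most $C$.
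This proves (1). By Lemma~\ref{lem:limit}, $M$ is connected and the convergence
is smooth with multiplicity one. So $M$ satisfies the bounds of
Lemma~\ref{lem:genus} for all $q$ and all $r\ge1$.

\emph{The tangent cone.} By (1), every tangent cone at infinity is an integral
varifold supported on $K$. Let $B$ be a small ball around an interior point of
$W$. For large $R$ and $L$, the ball $RB$ meets only the $\mu$ pieces $gP_L$
with $gW=W$. By~\eqref{eq:shape}, each of them is the graph of a bounded
function over a disk of radius comparable to $R$. The interior gradient estimate
shows that its slope in $RB$ is $O(1/R)$. Hence the tangent cone has
multiplicity $\mu$ on $W$, and by symmetry on all of $K$. This proves (2).

\emph{Limits along an axis.} Let $t_i\to+\infty$, and let $K_e$ be the limit of
$K-t_ie$. It is a union of at least three distinct half-planes bounded by
$\R e$, and is not contained in a plane. By Lemma~\ref{lem:limit}, a subsequence
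of $M-t_ie$ converges smoothly, with multiplicity one, to a connected surface
$M'$ of infinite genus at bounded distance from $K_e$. The argument of the
previous paragraph shows that the tangent cone at infinity of $M'$ is $K_e$ with
multiplicity $\mu$.

\emph{Curvature and genus.} The smooth convergence just obtained shows that the
curvature of $M$ is bounded within any fixed distance of the axes. The wall
$\nu_3^\perp$ is parallel to $v$, so $P_L\cup r_3P_L$ is still a graph.
By~\eqref{eq:shape}, every point of $P_L\cap B_{L/2}$ that is far from $\R e$
lies above the center of a unit disk in the domain of this graph. Heinz's
estimate bounds the curvature at such points. So $M$ has bounded curvature.

The surface $M$ and all its limits $M'$ have infinite genus. By compactness,
there is $r_0$ such that $M\cap B_{r_0}(te)$ has positive genus for every
$t\ge0$. Taking disjoint balls along the axis gives the lower bound in (4). The
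upper bound is in Lemma~\ref{lem:genus}.

\emph{The end.} Let $t$ and $t'-t$ be large. By Propositions~\ref{prop:graph}
and~\ref{prop:key}, the sets $P_L\cap\{t\le x\cdot e\le t'\}$ are connected and
meet all three walls. They subconverge to a connected subset of $M\setminus B_t$
that meets all three walls and contains $M\cap T\cap\{t<x\cdot e<t'\}$. The
$G$-orbit of this subset is therefore connected. Letting $t'\to\infty$, we see
that one component of $M\setminus B_t$ contains all of $M$ but a bounded set. So
$M$ has one end, which completes the proof of (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:towers}]
When $\mu=1$, the cone $K_e$ consists of two distinct planes. So the limit $M'$
found above is connected, properly embedded, and has density two at infinity.
By~\cite[Theorem~1.1]{bi2026}, every such surface is a catenoid or a singly
periodic Scherk surface. The catenoid is excluded because $M'$ has infinite
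genus.
\end{proof}

\subsection{Triply periodic surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Take the data of Example~\ref{ex:triple}. Then $H^{-1}P_L$ lies in the
tetrahedron $\{|\xi_2|\le\xi_1\le\xi_3\le1\}$. Its fourth face makes the angles
$\pi/2$, $\pi/2$ and $\pi/4$ with the other three. So the reflections in its
four faces generate a crystallographic group, with this tetrahedron as a
chamber. The proof of Proposition~\ref{prop:embedded} applies to this group if
we keep the edge of type $4$. It shows that the orbit of $H^{-1}P_L$ is a smooth,
embedded, triply periodic minimal surface. This surface is connected, because
$P_L$ meets all four faces.

By~\eqref{eq:shape}, the piece $H^{-1}P_L$ converges in the Hausdorff sense to
the triangle $W\cap\{\xi_3\le1\}$ as $L\to\infty$. By
Proposition~\ref{prop:min}, its area converges to the area of that triangle. The
orbit of the triangle is the union of the planes $\{\xi_i\in2\Z\}$. So every
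varifold limit of the periodic surfaces is an integral varifold with exactly
this support, and the areas force the multiplicity to be one.
\end{proof}

\end{document}
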